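# The Courant–Friedrichs transonic shock problem in three-dimensional nozzles without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady transonic shocks with prescribed exit pressure for the full three-dimensional Euler equations in two classes of nozzles. The first consists of all small perturbations of a divergent cone with arbitrary smooth cross-section. The second consists of slender nozzles whose cross-section changes in area and shape by an amount of order one. No symmetry is assumed, the shock is completely free, and the solution is locally unique. In the slender case we justify the quasi-one-dimensional theory with error bounds. The main point is that the entropy is $C^{1,\alpha}$ and the streamlines are unique, although the velocity gradient may be singular where the shock meets the wall.

## 1. Introduction

Courant and Friedrichs [5] posed the following problem. A supersonic gas enters the divergent part of a nozzle, and a suitably large pressure is prescribed at the exit. Show that a shock forms, with subsonic flow behind it, and that its position adjusts so that the exit pressure is attained.

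The main known results are these.

- For the two-dimensional Euler system, Li, Xin and Yin [9] solved the problem for general small perturbations of a sector. Fang and Xin [6] treated almost flat nozzles.
- Weng, Xie and Xin [15] treated axisymmetric flows in axisymmetric perturbations of a cone.
- Bae and Feldman [1] treated divergent nozzles of arbitrary cross-section for a non-isentropic potential model.
- For three-dimensional Euler flow in straight ducts, Chen [2] and Chen and Yuan [3] make the shock pass through a given point and prescribe the exit pressure only up to a constant.
- Liu, Xu and Yuan [11] treated a full spherical shell. Yuan and Zhao [18, 19] treated subsonic flows and shocks in periodic ducts with friction. These settings have no walls, and a spectral "S-Condition" is assumed.
- Weng and Xin [16] treated a cylindrical sector, and Weng [14] a hemispherical shell, without a spectral assumption. Weng and Yang [17] treated rectangular ducts with small forces. Here all walls are planes, and the data satisfy compatibility conditions that allow reflection.

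The three-dimensional Euler problem with curved walls has remained open, even for an exact circular cone with a non-axisymmetric exit pressure. Weng and Xin [16] identify the remaining difficulty as the loss of uniqueness of streamlines for a velocity that is only Hölder continuous. Weng [14] makes the same point for cones. We resolve this problem.

Throughout, the gas is polytropic with exponent $\gamma>1$, and flows are tangent to the wall. The entropy is $S$ and the Bernoulli function is $B$.

**Theorem A (perturbed cones).** Let $\Sigma_*\subsetneq\mathbb S^2$ be the closure of a connected open set with smooth boundary, and let
$$\mathcal C=\{\mathbf x:\ r_0\le|\mathbf x|\le r_1,\ \mathbf x/|\mathbf x|\in\Sigma_*\}.$$
Fix $\alpha\in(0,1)$ and any outgoing radial transonic shock solution in $\mathcal C$, with shock at $r_s\in(r_0,r_1)$. For sufficiently small $\delta$, take:

- any nozzle $\Psi(\mathcal C)$, where $\Psi$ is a diffeomorphism of $\mathbb R^3$ with $|\Psi-\mathrm{id}|_{C^4}\le\delta$;
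- any incoming Euler flow in this nozzle, given up to a fixed distance beyond $r_s$, that is $\delta$-close in $C^3$ to the radial supersonic flow;
- any exit pressure that is $\delta$-close in $C^3$ to the radial value.

Then there is a transonic shock solution with these data. The shock is $O(\delta)$-close to the radial one in $C^{1,\alpha}$, and the subsonic flow is $O(\delta)$-close in $C^\alpha$. The solution is unique in a fixed neighbourhood of the radial solution for the norm in (2.5).

The subsonic flow is classical away from the curves where the wall meets the shock and the exit. Up to the whole boundary, $S$ and $B$ are $C^{1,\alpha}$, the vorticity is $C^\alpha$, and streamlines are unique.

For smooth perturbations that leave the inlet unchanged, Proposition 8 constructs the incoming flow from radial inlet data.

The second theorem does not assume that the nozzle is close to one with an exact symmetric solution. A *hydraulic flow* for an area function $A(t)$ is a state with axial speed $\bar u(t)>0$ for which $\bar S$, $\bar B$ and $J=\bar\rho\bar uA$ are constant.

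**Theorem B (slender nozzles).** Let $\Sigma_t$ be a smooth family of closures of bounded connected smooth planar domains, defined for $t$ in a neighbourhood of $[t_-,1]$, where $t_-<0$. Assume it is constant near $t_-$. Put $A(t)=|\Sigma_t|/|\Sigma_0|$ and
$$N_\varepsilon=\{(x_1,x_\perp):\ t_-\le\varepsilon x_1\le1,\ x_\perp\in\Sigma_{\varepsilon x_1}\}.$$
Suppose a supersonic hydraulic flow on $[t_-,0]$ and a subsonic one on $[0,1]$ are joined by a normal shock at $t=0$, and that $A'(0)\ne0$.

Then for all small $\varepsilon$ the Euler equations have a transonic shock solution in $N_\varepsilon$ that equals the uniform hydraulic state near the inlet and has pressure $\bar p_+(1)$ on the exit plane. The shock lies in $|x_1|\le C\varepsilon$. Uniformly on its two sides,
$$u=\bar u_\pm(\varepsilon x_1)\big(1,\varepsilon\nabla_{x_\perp}\varphi(\varepsilon x_1,x_\perp)\big)+O(\varepsilon^2),\qquad (p,S)=(\bar p_\pm(\varepsilon x_1),\bar S_\pm)+O(\varepsilon^2).$$
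Here $\Delta\varphi(t,\cdot)=A'/A$ in $\Sigma_t$, and the normal derivative of $\varphi$ is the normal velocity of $\partial\Sigma_t$.

As usual for this problem, both theorems concern the nozzle downstream of the sonic throat. Friction is not included.

**Low regularity is unavoidable.** Take an exact cone and an exit pressure $\bar p+\delta f$ with $\partial_nf\not\equiv0$ on $\partial\Sigma_*$. If the solution were $C^1$ up to the boundary, the momentum equation would give $|\partial_np|=\rho|\mathrm{II}(u,u)|=O(\delta^2)$ on the wall, because the radial direction lies in the kernel of the second fundamental form. For small $\delta$ this contradicts the exit condition.

**Method.** There are three ingredients.

1. The velocity gradient is singular only on curves transverse to the flow, and it is integrable along streamlines. The flow map is therefore $C^{1,\alpha}$.
2. The entropy behind the shock depends on the slope of the shock, which we control only in a Hölder norm. A singularity of $\nabla S$ would be carried along the whole wall and destroy the first property. However, the shock meets the wall orthogonally, and at that angle the entropy jump is *stationary* with respect to the singular component of the slope. Lemma 7 turns this into a $C^{1,\alpha}$ bound.
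3. We represent the velocity by Weber's formula (see [13]). This gives a contraction in $C^\alpha$ with no loss of derivatives, uniformly in the length of the nozzle.

The gain of a derivative in a projected Weber formula is an idea used by Constantin [4]. The nonlocal linear problem in Section 4 is a divergence-form relative of those in [9, 14, 16].

## 2. A general theorem

We pull the nozzle back to a cylinder, so that its geometry is carried by a metric $g$.

Let $\Sigma\subset\mathbb R^2$ be the closure of a bounded connected smooth domain. Points are $(x,y)\in\mathbb R\times\Sigma$, and the wall is $\mathbb R\times\partial\Sigma$. The index $0$ denotes an $x$-component, a prime on a vector denotes its two $y$-components, and $e_0=\partial_x$. The operators $\nabla$ and $\operatorname{div}$ are Euclidean in these coordinates.

Fix a smooth function $\ell(y)$ equal to $\operatorname{dist}(y,\partial\Sigma)$ near $\partial\Sigma$. The field $Z=\nabla^\perp\ell\cdot\nabla_y$ is divergence free and tangent to $\partial\Sigma$.

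### 2.1 Equations

A state is $U=(v,S,B)$, where $v$ is the velocity 1-form. Put
$$V=g^{-1}v,\quad T=\tfrac{\gamma-1}{\gamma}\big(B-\tfrac12|v|_g^2\big),\quad \rho=e^{-S}T^{1/(\gamma-1)},\quad p=\rho T,\quad c^2=\gamma T.$$
For $C^1$ flows, the steady Euler equations are equivalent to Crocco's form
$$\operatorname{div}\big(\rho\sqrt{\det g}\,V\big)=0,\qquad VS=0,\qquad \iota_Vdv=T\,dS-dB.\tag{2.1}$$
These imply $VB=0$. The slip condition is $V\ell=0$ on the wall.

Consider a shock $x=\xi(y)$ with conormal $n=dx-d\xi$ and upstream state $U^-$. Let $m=n(V^-)^2/\big((c^-)^2|n|_g^2\big)$ be the squared normal Mach number. Near a transonic normal shock, the Rankine–Hugoniot conditions are equivalent to
$$v-v^-\parallel n,\qquad B=B^-,\qquad \rho\,n(V)=\rho^-n(V^-),\qquad S=S^-+\mathcal S(m),\tag{2.2}$$
where
$$\mathcal S(m)=\frac1{\gamma-1}\log\frac{2\gamma m-\gamma+1}{\gamma+1}-\frac\gamma{\gamma-1}\log\frac{(\gamma+1)m}{(\gamma-1)m+2}.$$
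Indeed, (2.2) are the classical shock relations. Conversely they determine the downstream state, because at fixed $B$, $S$ and tangential velocity the mass flux increases strictly with a subsonic normal velocity. Note that $\mathcal S(1)=0$ and
$$\mathcal S'(m)=\frac{2\gamma(m-1)^2}{m((\gamma-1)m+2)(2\gamma m-\gamma+1)}>0\qquad(m>1).$$
Thus (2.2) includes the entropy condition.

### 2.2 Reference flow and data

Fix a small $t_0>0$ and a smooth family $h(t,y)$ of metrics on $\Sigma$, for $-t_0\le t\le1+t_0$, with $\sqrt{\det h}=A(t)$. For $0<\varepsilon\le1$ put
$$L=1/\varepsilon,\qquad t=\varepsilon x,\qquad \bar g=dx^2+h(\varepsilon x,y).$$
Every hydraulic flow $\bar U=(\bar u(\varepsilon x)dx,\bar S,\bar B)$ solves (2.1) exactly for $\bar g$.

Fix a supersonic hydraulic flow $\bar U_-$ for $|t|\le t_0$ and a subsonic one $\bar U_+$ for $-t_0\le t\le1+t_0$, joined by a normal shock at $t=0$. They have the same $J$ and $\bar B$. Barred flow quantities without a sign refer to $\bar U_+$ at $t=\varepsilon x$. We assume one of the following.

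- **(I)** $\varepsilon=1$, $h=A(t)\sigma(y)$, and $A'(0)>0$.
- **(II)** $A'(0)\neq0$, and $\varepsilon$ is sufficiently small.

Let $\bar m=\bar u_-^2/\bar c_-^2$. The hydraulic equations give $\bar m'=\frac{\bar m(2+(\gamma-1)\bar m)}{\bar m-1}\frac{A'}A$. Set
$$\kappa=\mathcal S'(\bar m(0))\,\bar m'(0),\qquad u_*=\bar u_-(0)-\bar u_+(0)>0,\qquad k=\varepsilon\kappa/u_*.$$
Then $\kappa$ is nonzero and has the sign of $A'(0)$.

The data are a metric $g$ on $[-t_0,L+t_0]\times\Sigma$, a solution $U^-$ of (2.1) and the slip condition on $[-t_0,t_0]\times\Sigma$, an exit surface $x=L+\zeta(y)$, and an exit pressure $p_e(y)$. We assume
$$|g-\bar g|_{C^3}+|U^--\bar U_-|_{C^3}+\varepsilon|\zeta|_{C^3}+|p_e-\bar p_+(1)|_{C^3}\le\delta.\tag{2.3}$$

**Problem (P).** Find $\xi$ and a subsonic state $U$ on $\Omega=\{\xi(y)\le x\le L+\zeta(y)\}$ that satisfy (2.1), the slip condition, (2.2) on $x=\xi$, and $p=p_e$ on the exit.

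### 2.3 Spaces and statement

Fix $\alpha\in(0,1)$ and put $\beta=(1+\alpha)/2$, so that $\beta-\alpha=1-\beta$. We write $|\cdot|_0$, $[\cdot]_\nu$, $|\cdot|_\nu$ and $|\cdot|_{1,\nu}$ for the supremum norm and the usual Hölder seminorm and norms. Constants in $\lesssim$ depend only on the reference configuration and $\alpha$. **They never depend on $\varepsilon$.**

Let $M=[0,L]\times\Sigma$. Let $K$ be either $M$, with edge $E=\{0,L\}\times\partial\Sigma$, or $\Sigma$, with edge $E=\partial\Sigma$. Put
$$d_E=\min(1,\operatorname{dist}(\cdot,E)),\qquad K_r=\{d_E\ge r\},\qquad \langle\phi\rangle=\sup_{0<r\le1}\big(r^{1-\beta}|\phi|_{0;K_r}+r^\beta[\phi]_{\alpha;K_r}\big).$$
The space $X(K)$ consists of the continuous functions that are $C^1$ off $E$ and have finite norm
$$\|f\|_X=|f|_\beta+|Zf|_\alpha+\langle\nabla f\rangle.$$

To flatten $\Omega$, let $\pi(x,y)=y+c_*\tanh(x)\nabla\ell(y)$, with $c_*>0$ fixed and so small that $\pi(M)\subset\Sigma$. Set
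$$\Xi=(1-\varepsilon x)\,\xi\circ\pi+\varepsilon x\,\zeta,\qquad \Phi(x,y)=(x+\Xi,y).\tag{2.4}$$

**Theorem 1.** Assume (I) or (II). There are $c_0,c_1,C>0$, independent of $\varepsilon$, with the following property. If (2.3) holds with $\delta\le c_0\varepsilon$, then (P) has a solution with
$$\|(U-\bar U_+)\circ\Phi\|_{X(M)}+\|\nabla\xi\|_{X(\Sigma)}+\varepsilon|\xi|_0\le C\delta.\tag{2.5}$$
It is the only solution for which the left side is at most $c_1\varepsilon$. Moreover $S,B\in C^{1,\alpha}(\Omega)$ and $dv\in C^\alpha(\Omega)$. Each point of $\Omega$ lies on exactly one streamline, whose starting point on the shock is a $C^{1,\alpha}$ function of that point.

## 3. Three tools

The following facts follow directly from the definition.

- $X$ is an algebra containing $C^{1,\alpha}$, and it is preserved by composition with $C^2$ functions.
- Restriction to $x=0$ or $x=L$ maps $X(M)$ to $X(\Sigma)$.
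- Restriction to $\partial\Sigma$ maps $X(\Sigma)$ to $C^{1,\alpha}(\partial\Sigma)$, because of the term $|Zf|_\alpha$.
- Closed balls of $X$ are closed in $C^\alpha$, by Arzelà–Ascoli.

**Lemma 2.** (a) If $f\in C^\beta(K)$ vanishes on $E$, then $|f\phi|_\alpha\lesssim|f|_\beta\langle\phi\rangle$. This holds with any closed set in place of $E$.

(b) $\|f\circ\pi\|_{X(M)}\lesssim\|f\|_{X(\Sigma)}$.

*Proof.* (a) Normalize both norms to $1$. Then $|f|\le d_E^\beta$, so $|f\phi|\le d_E^{2\beta-1}=d_E^\alpha$. Take $z,\tilde z$ with $r=d_E(z)\ge d_E(\tilde z)$. If $|z-\tilde z|\ge r/2$, the last bound suffices. Otherwise both points lie in $K_{r/2}$, and the increment of $f\phi$ is
$$\lesssim|z-\tilde z|^\beta r^{\beta-1}+r^\beta r^{-\beta}|z-\tilde z|^\alpha\lesssim|z-\tilde z|^\alpha.$$

(b) Let $E_0=\{0\}\times\partial\Sigma$. The map $\pi$ has bounded derivatives, and $d_{\partial\Sigma}\circ\pi\gtrsim d_{E_0}$. This bounds $|f\circ\pi|_\beta$, and it bounds $\langle(\nabla f)\circ\pi\rangle$ with weights taken relative to $E_0$. Finally,
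$$Z(f\circ\pi)=(Zf)\circ\pi+\big(Z\pi-(\nabla^\perp\ell)\circ\pi\big)\cdot(\nabla f)\circ\pi.$$
The coefficient in parentheses is smooth and vanishes at $x=0$, so (a) applies. ∎

**Lemma 3 (transport).** Let $\theta\in X(M;\mathbb R^2)$ satisfy $\theta\cdot\nabla\ell=0$ on the wall and $L\|\theta\|_X\le1$. Put $D=\partial_x+\theta\cdot\nabla_y$. Through each point of $M$ there is exactly one integral curve of $D$, and it runs from $x=0$ to $x=L$.

For $F\in X(M)$ and $f^\circ\in C^{1,\alpha}(\Sigma)$, the problem $Df=F$, $f(0,\cdot)=f^\circ$ has a unique solution, and
$$|f|_{1,\alpha}\lesssim|f^\circ|_{1,\alpha}+L\|F\|_X.\tag{3.1}$$
Every $f\in C^{1,\alpha}(M)$ satisfies
$$|f|_\alpha\lesssim|f(0,\cdot)|_\alpha+L|Df|_\alpha.\tag{3.2}$$

*Proof.* Let $r(x)=\min(1,x,L-x)$. The slice $\{x\}\times\Sigma$ lies in $M_{r(x)}$. Hence $|\theta(x,\cdot)|_{1,\alpha}\lesssim r(x)^{-\beta}\|\theta\|_X$, and likewise for $F$. Also $\int_0^Lr^{-\beta}dx\lesssim L$.

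By Gronwall's inequality and tangency to the wall, the flow $\phi(\tilde x;x,y)$ of $\theta$ is unique, preserves $\Sigma$, is uniformly $C^{1,\alpha}$ in $y$, and is uniformly Lipschitz in all its variables. The formula
$$f(x,y)=f^\circ(\phi(0;x,y))+\int_0^xF(\tilde x,\phi(\tilde x;x,y))\,d\tilde x$$
now gives (3.2), and it gives (3.1) on each slice.

Along an integral curve, $\nabla_yf$ has derivative $\nabla_yF-(\nabla_y\theta)^{\mathsf T}\nabla_yf$. This is bounded by a multiple of $r^{\beta-1}$ times the right side of (3.1). So $\nabla_yf$ is $C^\beta$ along the curves and $C^\alpha$ on the slices, hence $C^\alpha$ on $M$. The same then holds for $\partial_xf=F-\theta\cdot\nabla_yf$. ∎

**Lemma 4.** For $f_1,f_2\in C^{1,\alpha}(M)$ with $f_1(0,\cdot)=0$, there is a 1-form $Q=Q(f_1,f_2)$, bilinear in $(f_1,f_2)$, whose pullback to $x=0$ vanishes and which satisfies $dQ=df_1\wedge df_2$ and
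$$|Q|_{1,\alpha}\lesssim|f_1|_{1,\alpha}|f_2|_{1,\alpha},\qquad |Q|_\alpha\lesssim\min\big(|f_1|_\alpha|f_2|_{1,\alpha},\ |f_1|_{1,\alpha}|f_2|_\alpha\big).$$

*Proof.* Extend $f_1,f_2$ to $\mathbb R^3$ by higher-order reflections and cutoffs, first in $y$ and then in $x$. This extension is linear and bounded on $C^\alpha$ and $C^{1,\alpha}$, uniformly in $L$. Let
$$\Pi=I+\nabla(1-\Delta)^{-1}\operatorname{div}=(1-\Delta)^{-1}(I+\operatorname{curl}\operatorname{curl}).$$
The Schauder estimates for $1-\Delta$ give
$$|\Pi W|_\alpha\lesssim|W|_\alpha,\qquad|\Pi W|_{1,\alpha}\lesssim|W|_\alpha+|\operatorname{curl}W|_\alpha,\qquad|\Pi\nabla f|_\alpha\lesssim|f|_\alpha.$$
Therefore
$$Q_1=\Pi(f_1\nabla f_2)=\Pi\nabla(f_1f_2)-\Pi(f_2\nabla f_1)$$
satisfies all the bounds. It differs from $f_1df_2$ by an exact form, so its pullback to $\{0\}\times\Sigma$ is closed. Extend that pullback independently of $x$ and subtract it from $Q_1$. ∎

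## 4. The linear problem

Define
$$a=\frac{1-\bar u^2/\bar c^2}{\bar u}>0,\qquad H=\frac{h^{-1}}{\bar u},\qquad\mathbb A=\operatorname{diag}(a,H),\qquad q=1+\frac{a\bar T}{\bar u}>0.\tag{4.1}$$
We use the standard local Schauder estimates at a smooth boundary: the $C^{1,\nu}$ estimate for conormal problems in divergence form with $C^\nu$ coefficients and data [10, Ch. 5], and the $C^{2,\alpha}$ estimate for oblique derivative problems [7, §6.7].

**Lemma 5.** Suppose $\int_\Sigma G_0=\int_\Sigma G_L$. Consider the Neumann problem in which the flux $\mathbb A\nabla\chi+F$ is divergence free in $M$, is tangent to the wall, and has $0$-component $G_0$ at $x=0$ and $G_L$ at $x=L$. Its weak solution, which is unique up to a constant, satisfies
$$|\nabla\chi|_\nu\lesssim|(F,G_0,G_L)|_\nu\quad(\nu=\alpha,\beta),\qquad\|\nabla\chi\|_X\lesssim\|(F,G_0,G_L)\|_X.$$

*Proof.* **Step 1: a local energy bound uniform in $L$.** Let $\bar\chi(x)$ be the mean of $\chi(x,\cdot)$. Let $\varpi=e^{-\lambda|x-x_*|}$, with $x_*\in[0,L]$ and a small fixed $\lambda>0$. Test the equation with
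$$\phi=\varpi(\chi-\bar\chi)+\int_0^x\varpi\,\partial_x\bar\chi,\qquad\nabla\phi=\varpi\nabla\chi+(\partial_x\varpi)(\chi-\bar\chi)e_0.$$
Put $I^2=\int_M\varpi|\nabla\chi|^2$. For small $\lambda$, Poincaré's inequality on $\Sigma$ gives $\int\mathbb A\nabla\chi\cdot\nabla\phi\gtrsim I^2$.

Since $\int\varpi\,dx\lesssim1$, we have $|\int F\cdot\nabla\phi|\lesssim|F|_0I$ and $|\int_0^L\varpi\,\partial_x\bar\chi|\lesssim I$. The trace inequality on the unit cylinder at either end bounds the $L^2$ norm of $\varpi(\chi-\bar\chi)$ on that end by $CI$. Hence $I\lesssim|(F,G_0,G_L)|_0$, uniformly in $x_*$.

**Step 2: the $C^\nu$ bound.** Away from the ends, use Step 1 and the local Schauder estimate.

Near $x=0$, choose $\psi\in C^{1,\nu}$ with $a\partial_x\psi=G_0-F^0$ on $x=0$ and with norm controlled by the data. For example, take $x$ times the mollification at scale $x$ of an extension of $(G_0-F^0(0,\cdot))/a(0)$. Then $\chi-\psi$ has zero conormal data on $x=0$ and on the wall, with $F$ replaced by
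$$\tilde F=F+\mathbb A\nabla\psi-G_0(y)e_0,\qquad\tilde F^0(0,\cdot)=0.$$
Reflect $\chi-\psi$, $\mathbb A$ and $\tilde F'$ evenly across $x=0$, and reflect $\tilde F^0$ oddly. Since $\mathbb A$ is block diagonal, we get a conormal problem with $C^\nu$ coefficients and data in a smooth cylinder. The local estimate applies. The end $x=L$ is treated in the same way.

**Step 3: the weighted bound.** From now on normalize the $X$ norm of the data to $1$. Let $z\in M_r$. For a small fixed $c$, the ball of radius $cr$ about $z$ meets at most one face of $M$.

Let $\tilde\chi$ be $\chi$ minus its affine Taylor polynomial at $z$. By Step 2, $|\tilde\chi|\lesssim r^{1+\beta}$ and $|\nabla\tilde\chi|\lesssim r^\beta$ in this ball. The function $\tilde\chi$ solves the same problem with $F$ replaced by $F+\mathbb A\nabla\chi(z)$. Its conormal derivative is $O(r^\beta)$. The first derivatives of its data are $O(r^{\beta-1})$, with $C^\alpha$ seminorms $O(r^{-\beta})$.

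The rescaled $C^{2,\alpha}$ estimate gives $|\nabla^2\chi|\lesssim r^{\beta-1}$ and $[\nabla^2\chi]_\alpha\lesssim r^{\beta-1-\alpha}=r^{-\beta}$ on the ball of half the radius. For pairs of points of $M_r$ that are farther apart, the first bound implies the second. Thus $\langle\nabla^2\chi\rangle\lesssim1$.

**Step 4: the derivative along the edge.** The flow $\phi_\tau$ of $Z$ preserves $M$, its faces and volume. For $f\in X$ we have $f\circ\phi_\tau-f=\int_0^\tau(Zf)\circ\phi_{\tilde\tau}\,d\tilde\tau$, so $|f\circ\phi_\tau-f|_\alpha\lesssim|\tau|\,\|f\|_X$ for $|\tau|\le1$.

It follows that $\chi\circ\phi_\tau$ solves a Neumann problem whose coefficients and data differ from the original ones by $O(\tau)$ in $C^\alpha$. Apply Step 2 to $\chi\circ\phi_\tau-\chi$, placing the coefficient error in $F$. This gives $|(\nabla\chi)\circ\phi_\tau-\nabla\chi|_\alpha\lesssim|\tau|$. Dividing by $\tau$ and letting $\tau\to0$ gives $|Z\nabla\chi|_\alpha\lesssim1$. ∎

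Write $\chi^\circ=\chi(0,\cdot)$. The linearized shock problem is
$$\begin{gathered}\mathbf j=\mathbb A\nabla\chi-kq\chi^\circ e_0+F,\qquad\operatorname{div}\mathbf j=0,\qquad\mathbf j'\cdot\nabla\ell=0\ \text{ on the wall},\\ \mathbf j^0=G_0\ \text{ at }x=0,\qquad a\,\partial_x\chi=G_L\ \text{ at }x=L.\end{gathered}\tag{4.2}$$
In the weak formulation, the last condition reads $\mathbf j^0=G_L+F^0-kq\chi^\circ$.

**Proposition 6.** Under (I) or (II), problem (4.2) has a unique solution $\chi\in C^{1,\nu}$ for all $C^\nu$ data, where $\nu=\alpha,\beta$. It satisfies
$$|\nabla\chi|_\nu+\varepsilon|\chi^\circ|_0\lesssim|(F,G_0,G_L)|_\nu,\qquad\|\nabla\chi\|_X\lesssim\|(F,G_0,G_L)\|_X.$$

*Proof.* Write $\chi^\circ=\chi_*+f$, with $\chi_*$ constant and $f$ of mean zero. The solvability condition of Lemma 5 is
$$k\chi_*\,q|_{x=L}\,|\Sigma|=\int_\Sigma\big(G_L+F^0(L,\cdot)-G_0\big).$$
This determines $\chi_*$ and bounds $\varepsilon|\chi_*|$ by the data.

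Given $f$, solve the resulting Neumann problem, normalized by $\bar\chi(0)=\chi_*$. Problem (4.2) becomes $f=k\mathcal Kf+f_1$ in the space of mean-zero $C^\nu$ functions. Here $f_1$ is bounded by the data, and $\mathcal K$ is linear and bounded from $C^\nu$ to $C^{1,\nu}$, uniformly in $\varepsilon$.

In case (II), $k=O(\varepsilon)$, so $I-k\mathcal K$ has a uniformly bounded inverse.

In case (I), $\mathcal K$ is compact, so it suffices to prove uniqueness. Let $\chi$ solve (4.2) with zero data. Let $\chi_\lambda(x)$ be its coefficient along a Neumann eigenfunction of $-\Delta_\sigma$ with eigenvalue $\lambda\ge0$. Since $\det\sigma=1$, the weak formulation gives
$$a\,\partial_x\chi_\lambda=kq\,\chi_\lambda(0)+\lambda\int_0^x\frac{\chi_\lambda}{A\bar u},\qquad\partial_x\chi_\lambda(1)=0.$$
Here $kq>0$. If $\chi_\lambda(0)>0$, the first equation forces $\partial_x\chi_\lambda>0$ on $[0,1]$, contradicting the second. The case $\chi_\lambda(0)<0$ is symmetric. So $\chi_\lambda(0)=0$, and Gronwall's inequality gives $\chi_\lambda\equiv0$.

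This proves existence, uniqueness and the first estimate. For $\nu=\beta$, that estimate bounds $kq\chi^\circ$ in $C^{1,\beta}\subset X$. Lemma 5 then gives the second estimate. ∎

## 5. The nonlinear terms

The unknowns are $\xi$ and
$$w=\Phi^*(v-\bar u_+dx),\qquad s=S\circ\Phi-\bar S_+,\qquad b=B\circ\Phi-\bar B.$$
We add the streamline slope $\theta$ as an independent unknown, so that it is exactly tangent to the wall throughout the iteration.

Let $\delta\le R$, and suppose that $\mu:=LR\le\mu_0$, where $\mu_0$ is small. Let $\mathfrak B_R$ be the set of tuples $\mathbf u=(w,s,b,\theta,\xi)$ with $\theta\cdot\nabla\ell=0$ on the wall and
$$\|\mathbf u\|:=\|(w,s,b,\theta)\|_{X(M)}+\|\nabla\xi\|_{X(\Sigma)}+\varepsilon|\xi|_0\le R.$$
This set is complete for the weaker norm
$$|\mathbf u|_*=|(w,s,b,\theta)|_\alpha+|\nabla\xi|_\alpha+\varepsilon|\xi|_0.$$

For a function $f$ that depends on $\mathbf u$, let $\operatorname{Lip}f$ be its Lipschitz constant as a map $(\mathfrak B_R,|\cdot|_*)\to C^\alpha$. We call $f$ a **remainder** in $X$, or in $C^{1,\alpha}$, if
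$$\text{its norm in that space is}\ \lesssim\delta+R\mu^{1-\beta},\qquad\text{and}\qquad\operatorname{Lip}f\lesssim\mu.$$
Constants are independent of $\varepsilon$, $\delta$ and $R$. Note that $R\le\mu$.

### 5.1 Interior terms

Put $\mathbf z=(w,s,b,\varepsilon\Xi,\partial_x\Xi)$ and $P=\nabla_y\Xi$. By (2.3), (2.4) and Lemma 2(b),
$$\|\mathbf z\|_X\lesssim R,\qquad\|P\|_X+\|\Xi\|_X\lesssim\mu,\qquad\operatorname{Lip}\mathbf z+\operatorname{Lip}P\lesssim1.\tag{5.1}$$
In particular $\Phi:M\to\Omega$ is a $C^{1,\beta}$ diffeomorphism, and it is $C^{2,\alpha}$ off the edge. Since $\operatorname{Lip}\Xi\lesssim L$,
$$|f|_{C^2}\lesssim\delta\quad\Longrightarrow\quad|f\circ\Phi|_{1,\alpha}\lesssim\delta,\qquad\operatorname{Lip}(f\circ\Phi)\lesssim L\delta\le\mu.\tag{5.2}$$
The same holds for $f(\xi(y),y)$. We apply (5.2) first to $\Gamma=(g-\bar g)\circ\Phi$.

A tuple $\mathbf u$ defines a state on $\Omega$. Its velocity at $\Phi(x,y)$ is
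$$v_0=\bar u_+(t+\varepsilon\Xi)+\frac{w_0}{1+\partial_x\Xi},\qquad v'=w'-\frac{w_0P}{1+\partial_x\Xi}.$$
From now on, quantities belonging to this state are composed with $\Phi$. The velocity field and the normalized mass flux on $M$ are
$$\tilde V=\Big(\frac{V^0-P\cdot V'}{1+\partial_x\Xi},\,V'\Big),\qquad j=J^{-1}\rho\sqrt{\det g}\,(1+\partial_x\Xi)\,\tilde V.$$
Equations (2.1) become
$$\operatorname{div}j=0,\qquad\tilde Vs=0,\qquad\iota_{\tilde V}dw=T\,ds-db.\tag{5.3}$$

The quantities $j$, $p$, $T$, $\tilde V$ are smooth functions of $(t,y,\mathbf z,P,\Gamma)$. When $(w,s,b,\Gamma)=0$, we have $j=e_0$ and $p=\bar p_+(t+\varepsilon\Xi)$, whatever the other arguments are. Linearizing in $(w,s,b)$ gives
$$\begin{aligned}j&=e_0+\big(aw_0-s+b/\bar c^2,\ Hw'\big)+N,\\ \log p&=\log\bar p_+(t+\varepsilon\Xi)-s+(b-\bar uw_0)/\bar T+N_p.\end{aligned}\tag{5.4}$$
By Taylor's formula, each term of $N$ and $N_p$ is a smooth coefficient multiplied either by a component of $\Gamma$, or by a component of $(w,s,b)$ and a component of $(\mathbf z,P)$. By (5.1) and (5.2), $N$ and $N_p$ are remainders in $X$.

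Similarly, the functions
$$F_\eta=T/\tilde V^0-\bar T/\bar u,\qquad F_\tau=1/\tilde V^0-1/\bar u$$
vanish when $(\mathbf z,\Gamma)=0$, for every $P$. Hence
$$\|(F_\eta,F_\tau)\|_X\lesssim R,\qquad\operatorname{Lip}(F_\eta,F_\tau)\lesssim1.\tag{5.5}$$

### 5.2 Terms on the shock

Let $\Lambda(x,y)=\int_0^x\big(v_0^-(\tilde x,y)-\bar u_+(\varepsilon\tilde x)\big)d\tilde x$. With summation over $i=1,2$,
$$v^--\bar u_+dx=d\Lambda+\omega_i\,dy^i,\qquad|\omega_i|_{C^2}\lesssim\delta.$$
Define on $\Sigma$
$$\begin{gathered}\omega_i^\circ=\omega_i(\xi,y),\qquad b^\circ=B^-(\xi,y)-\bar B,\qquad\Lambda_1=\Lambda(\xi,y)-u_*\xi,\\ G_0=J^{-1}\big(\rho^-\sqrt{\det g}\;n(V^-)\big)(\xi,y)-1.\end{gathered}$$
By (5.2), $\omega_i^\circ$ and $b^\circ$ are remainders in $C^{1,\alpha}$, and $G_0$ is a remainder in $X$.

The function $\partial_x\Lambda-u_*$ is the sum of a smooth function of $\varepsilon x$ vanishing at $0$ and a term that is $O(\delta)$ in $C^2$. Also $|\nabla_y\Lambda|_{C^2}\lesssim\delta$. Therefore
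$$\|\nabla\Lambda_1\|_X+\varepsilon|\Lambda_1|_0\lesssim\delta+R^2,\qquad\operatorname{Lip}(\nabla\Lambda_1,\varepsilon\Lambda_1)\lesssim\mu.\tag{5.6}$$

Finally put $\mathcal G(x,y,P)=S^-(x,y)+\mathcal S(m)-\bar S_+$, where $m$ is computed at $(x,y)$ with $n=dx-P\cdot dy$. The shock conditions (2.2) say exactly that, at $x=0$,
$$w'=\nabla_y\big[\Lambda(\xi(y),y)\big]+\omega^\circ,\qquad b=b^\circ,\qquad j^0=1+G_0,\qquad s=\mathcal G(\xi,y,\nabla\xi).\tag{5.7}$$

For a general $\xi$ the last expression is only in $X(\Sigma)$, which is not enough for Lemma 3. We correct it by a term that vanishes for true solutions.

Let $\vartheta=\partial_P\mathcal G(\xi,y,\nabla\xi)$. Let $\hat\vartheta$ be the boundary value of $\vartheta\cdot\nabla\ell$, extended constantly along the normals to $\partial\Sigma$ and multiplied by a fixed cutoff. Set
$$s_1=\mathcal G(\xi,y,\nabla\xi)-\varepsilon\kappa\xi-\hat\vartheta\,\nabla\ell\cdot\nabla\xi.$$

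**Lemma 7 (regularity of the entropy).**

(a) The function $s_1$ is a remainder in $C^{1,\alpha}(\Sigma)$.

(b) If the state defined by $\mathbf u$ satisfies the slip condition and $v-v^-\parallel n$ on the shock, then $\hat\vartheta=0$.

*Proof.* (a) For $g=\bar g$ and $U^-=\bar U_-$, the function $\mathcal G$ equals
$$\mathcal S\Big(\frac{\bar m(t)}{1+h^{-1}(P,P)}\Big)-\mathcal S(\bar m(0)).$$
So $\mathcal G_1=\mathcal G-\varepsilon\kappa x$ is the sum of two terms. One is a smooth function of $(t,y,P)$ that vanishes to second order at $(t,P)=0$. The other is $O(\delta)$ in $C^3$. Evaluating at $(\xi,y,\nabla\xi)$, we get
$$|\mathcal G_1|_\alpha+|\partial_y\mathcal G_1|_\alpha\lesssim\delta+R^2,\qquad|\partial_x\mathcal G_1|_\alpha+\|\vartheta\|_X\lesssim R,\qquad\operatorname{Lip}\mathcal G_1\lesssim\mu,\qquad\operatorname{Lip}\vartheta\lesssim1.$$
Boundary values of functions in $X(\Sigma)$ are $C^{1,\alpha}$, so $|\hat\vartheta|_{1,\alpha}\lesssim R$. Also $\operatorname{Lip}\hat\vartheta\lesssim1$. Hence $|s_1|_0\lesssim\delta+R^2$ and $\operatorname{Lip}s_1\lesssim\mu$.

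In the interior of $\Sigma$,
$$\partial_is_1=\partial_x\mathcal G_1\,\partial_i\xi+\partial_{y^i}\mathcal G_1-\partial_i(\hat\vartheta\nabla\ell)\cdot\nabla\xi+(\vartheta-\hat\vartheta\nabla\ell)\cdot\nabla\partial_i\xi.$$
The first three terms are $O(\delta+R^2)$ in $C^\alpha$. For the last term, write
$$\vartheta-\hat\vartheta\nabla\ell=(\vartheta\cdot\nabla^\perp\ell)\nabla^\perp\ell+\vartheta_1.$$
Then $|\vartheta_1|_\beta\lesssim R$ and $\vartheta_1=0$ on $\partial\Sigma$. The last term becomes
$$(\vartheta\cdot\nabla^\perp\ell)\,Z\partial_i\xi+\vartheta_1\cdot\nabla\partial_i\xi.$$
This is $O(R^2)$ in $C^\alpha$, by the definition of $X$ and Lemma 2(a).

(b) On the curve where the shock meets the wall, $v-v^-$ is a nonzero multiple of $n$, and $V\ell=V^-\ell=0$. Hence $g^{-1}(n,d\ell)=0$.

Varying $P$ in the direction $\nabla\ell$ replaces $n$ by $n-\tau\,d\ell$. This leaves $n(V^-)$ unchanged, and it changes $|n|_g^2$ by $O(\tau^2)$. So $\partial_Pm\cdot\nabla\ell=0$, and therefore $\vartheta\cdot\nabla\ell=0$ on $\partial\Sigma$. ∎

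## 6. Proof of Theorem 1

### Step 1: transported quantities

Given $\mathbf u\in\mathfrak B_R$, let $D=\partial_x+\theta\cdot\nabla_y$. Use Lemma 3 to solve
$$D(\tilde Y,\tilde\eta,\tilde\tau)=(-\theta,F_\eta,F_\tau),\qquad(\tilde Y,\tilde\eta,\tilde\tau)|_{x=0}=0.$$
Then $Y=y+\tilde Y$ is the starting point of the integral curve through $(x,y)$. Put
$$s^*=(\varepsilon\kappa\xi+s_1)\circ Y,\qquad b^*=b^\circ\circ Y,\qquad\omega_i^*=\omega_i^\circ\circ Y.$$

If $D_1f_1=F_1$ and $D_2f_2=F_2$, then $D_1(f_1-f_2)=F_1-F_2-(\theta_1-\theta_2)\cdot\nabla_yf_2$. So (3.2) gives
$$\operatorname{Lip}f\lesssim\operatorname{Lip}f(0,\cdot)+L\operatorname{Lip}(Df)+L\sup_{\mathfrak B_R}|f|_{1,\alpha}.\tag{6.1}$$
By (3.1), (6.1) and (5.5), the functions $b^*$ and $\omega_i^*$ are remainders in $C^{1,\alpha}$, and
$$|(\tilde Y,\tilde\eta,\tilde\tau)|_{1,\alpha}\lesssim\mu,\qquad\operatorname{Lip}(\tilde Y,\tilde\eta,\tilde\tau)\lesssim L,\qquad|s^*|_{1,\alpha}\lesssim R,\qquad\operatorname{Lip}s^*\lesssim1.\tag{6.2}$$

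We claim that $\tilde s=s^*-\varepsilon\kappa\xi(y)$ is also a remainder in $C^{1,\alpha}$. The function $(\nabla\xi)\circ Y-\nabla\xi$ is $O(R\mu^\beta)$ in $C^0$ and $O(R)$ in $C^\beta$. By interpolation it is $O(R\mu^{\beta-\alpha})$ in $C^\alpha$. Thus $|\xi\circ Y-\xi|_{1,\alpha}\lesssim R\mu^{1-\beta}$, and Lemma 7(a) gives the required bound on $|\tilde s|_{1,\alpha}$.

Moreover $\tilde s(0,\cdot)=s_1$ and $D\tilde s=-\varepsilon\kappa\,\theta\cdot\nabla\xi$. So (6.1) gives $\operatorname{Lip}\tilde s\lesssim\mu$, which proves the claim.

### Step 2: the Weber form

Define
$$W=\omega_i^*dy^i-Q(\tilde Y^i,\omega_i^*)+Q(\tilde\eta,s^*)-Q(\tilde\tau,b^*).$$
Its pullback to $x=0$ is $\omega_i^\circ dy^i$.

By Lemma 4 and (6.2), each $Q$ term is $O(\mu R)$ in $C^{1,\alpha}$. In a difference of two such terms, we measure the differenced argument in $C^\alpha$. This gives a Lipschitz constant $\lesssim L\cdot R+\mu\cdot1\lesssim\mu$. Hence $W$ is a remainder in $C^{1,\alpha}$.

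Now put
$$W^*=\bar u^{-1}(b^*-\bar Ts^*)\,dx+W,\qquad\eta=\tilde\eta+\int_0^x\frac{\bar T}{\bar u},\qquad\tau=\tilde\tau+\int_0^x\frac1{\bar u}.$$
Then
$$dW^*=d\eta\wedge ds^*-d\tau\wedge db^*+d\omega_i^*\wedge dY^i.\tag{6.3}$$
We have $D\eta=T/\tilde V^0$ and $D\tau=1/\tilde V^0$, while $D$ annihilates $s^*$, $b^*$, $\omega^*$ and $Y$. Therefore
$$\tilde V^0\,\iota_DdW^*=T\,ds^*-db^*.\tag{6.4}$$

### Step 3: the contraction

For a function $\chi$ to be determined, set
$$\begin{gathered}\hat\xi=(\chi^\circ-\Lambda_1)/u_*,\qquad\hat s=\varepsilon\kappa\hat\xi+\tilde s,\qquad\hat b=b^*,\qquad\hat w=d\chi+\bar u^{-1}(\hat b-\bar T\hat s)\,dx+W,\\ \hat j=e_0+\big(a\hat w_0-\hat s+\hat b/\bar c^2,\ H\hat w'\big)+N,\qquad\hat\theta=\hat j'/\hat j^0.\end{gathered}\tag{6.5}$$
We require that $\hat j$ be divergence free and tangent to the wall, that $\hat j^0=1+G_0$ at $x=0$, and that
$$-\hat s+(\hat b-\bar u\hat w_0)/\bar T+N_p=\log\frac{p_e}{\bar p_+(1+\varepsilon\zeta)}\qquad\text{at }x=L.$$

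Since $\hat s=k\chi^\circ-k\Lambda_1+\tilde s$ and $a/\bar u+1/\bar c^2=1/\bar u^2$, these requirements are exactly problem (4.2) for $\mathbf j=\hat j-e_0$, with
$$\begin{gathered}F^0=q(k\Lambda_1-\tilde s)+b^*/\bar u^2+aW_0+N^0,\qquad F'=HW'+N',\\ G_L=\Big[-aW_0+\frac{a\bar T}{\bar u}\Big(N_p-\log\frac{p_e}{\bar p_+(1+\varepsilon\zeta)}\Big)\Big]_{x=L}.\end{gathered}$$
All of $F$, $G_0$ and $G_L$ are remainders in $X$.

Proposition 6 determines $\chi$, and hence a map $\mathcal T\mathbf u=(\hat w,\hat s,\hat b,\hat\theta,\hat\xi)$. The new slope $\hat\theta$ is tangent to the wall. Apply Proposition 6 to $\chi$, and with $\nu=\alpha$ to differences. Together with (5.6) and (6.5), this gives
$$\|\mathcal T\mathbf u\|\le C_1(\delta+R\mu^{1-\beta}),\qquad|\mathcal T\mathbf u_1-\mathcal T\mathbf u_2|_*\le C_1\mu\,|\mathbf u_1-\mathbf u_2|_*.$$
Here we used that $\varepsilon\hat\xi$, viewed as a function on $M$, lies in $C^{1,\beta}\subset X(M)$.

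We may assume $C_1\ge1$. Fix $\mu_0$ with $C_1\mu_0^{1-\beta}\le\frac12$. Then $\mathcal T$ is a contraction of $\mathfrak B_R$ into itself whenever $2C_1\delta\le R\le\mu_0\varepsilon$. For small $c_0$, it follows that $\mathcal T$ has exactly one fixed point in $\mathfrak B_{\mu_0\varepsilon}$, and this point lies in $\mathfrak B_{2C_1\delta}$.

### Step 4: the fixed point solves (P)

At the fixed point,
$$s=s^*,\qquad b=b^*,\qquad w=d\chi+W^*,\qquad\chi^\circ=\Lambda(\xi,y).$$
By (5.4), $\hat j=j$. So mass is conserved, the slip and exit conditions hold, and $D=\tilde V/\tilde V^0$. Now $Ds^*=0$ and (6.4) give the other two equations in (5.3).

The first three conditions in (5.7) hold by construction. Lemma 7(b) therefore gives $\hat\vartheta=0$. Hence $s(0,\cdot)=\varepsilon\kappa\xi+s_1=\mathcal G(\xi,y,\nabla\xi)$, which is the fourth condition.

The estimate (2.5) follows from $\|\mathbf u\|\le2C_1\delta$, and it implies that the flow is subsonic. The remaining regularity statements follow from Lemma 3 and (6.3), since $\Phi$ is a $C^{1,\beta}$ diffeomorphism.

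### Step 5: uniqueness

Take any solution for which the left side of (2.5) is at most $c_1\varepsilon$, and put $\theta=j'/j^0$. If $c_0$ and $c_1$ are small, the resulting tuple $\mathbf u$ lies in $\mathfrak B_{\mu_0\varepsilon}$.

By Lemma 7(b), $\hat\vartheta=0$. Since $s$ and $b$ are constant along streamlines, (5.7) gives $s=s^*$ and $b=b^*$.

Let $\Theta=w-W^*\in X$. By (5.3) and (6.4), $\iota_Dd\Theta=0$ for $0<x<L$. By (5.7), the pullback of $\Theta$ to $x=0$ is $d[\Lambda(\xi,y)]$. Use Lemma 3 to define $\chi$ by
$$D\chi=\Theta(D),\qquad\chi^\circ=\Lambda(\xi,y).$$

Take a $C^1$ arc in a slice $\{x\}\times\Sigma$ with $0<x<L$, and flow it back along $D$ to the slice $\tilde x>0$. The form $d\Theta$ vanishes on the $C^1$ surface swept out. Apply Stokes' theorem and let $\tilde x\to0$. We find that the integral of $\Theta$ over the arc equals the increment of $\chi$ along it. So $\Theta$ and $d\chi$ agree on the slices and on $D$, and hence $\Theta=d\chi$.

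With this $\chi$, the formulas (6.5) return $\mathbf u$, and all the requirements of Step 3 hold. By the uniqueness in Proposition 6, $\mathcal T\mathbf u=\mathbf u$. So $\mathbf u$ is the fixed point found above. ∎

## 7. The incoming flow, and proofs of Theorems A and B

**Proposition 8.** Suppose $h$ and the supersonic flow $\bar U_-$ are defined for $t_-\le t\le t_0$, where $t_-<-t_0$. Let $g$ be smooth on $[t_-L,t_0]\times\Sigma$ and equal to $\bar g$ near the inlet $x=t_-L$. Assume
$$|g-\bar g|_{C^5}+L|\partial_x(g-\bar g)|_{C^5}\le\delta.$$
If $\delta/\varepsilon$ is small, there is a smooth Euler flow $U^-$ on this cylinder that satisfies the slip condition, equals $\bar U_-$ near the inlet, and satisfies $|U^--\bar U_-|_{C^3}\lesssim\delta$.

*Proof.* Take $v=\bar u_-dx+d\psi$, $S=\bar S_-$ and $B=\bar B$. The problem reduces to
$$\operatorname{div}\mathcal J=0,\qquad\mathcal J'\cdot\nabla\ell=0\ \text{ on the wall},$$
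where $\mathcal J=J^{-1}\rho\sqrt{\det g}\,V-e_0$. This is a smooth function of $(\varepsilon x,y,g-\bar g,\nabla\psi)$ that vanishes when its last two arguments do.

The matrix $\mathbb B=\partial\mathcal J/\partial(\nabla\psi)$ is symmetric. It is close to $\bar{\mathbb B}=\operatorname{diag}(a_-,H_-)$, defined as in (4.1) with $\bar U_-$ in place of $\bar U_+$. Since $a_-<0$ and $H_->0$, this is a quasilinear wave equation with time $x$ and a conormal boundary condition. Zero Cauchy data at the inlet are compatible to all orders.

By Koch's theorem [8, Theorem 1.1], such a problem has a local smooth solution. The solution continues as long as $(\psi,\nabla\psi)$ stays in a compact subset of the region where these sign conditions hold and $\nabla^2\psi$ stays bounded.

Let $\|\cdot\|$ denote the norm of $L^2(\Sigma)$, and put
$$\mathcal N(x)=\delta+\sum_{|I|\le5}\|\partial_{x,y}^I\nabla\psi(x,\cdot)\|.$$
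This controls the derivatives of $\nabla\psi$ up to order three pointwise. By continuity, it suffices to prove $\mathcal N\lesssim\delta$ under the assumption $\mathcal N\le c\varepsilon$, with $c$ small.

For $0\le n\le5$, put $\psi_n=\partial_x^n\psi$ and write $\partial_x^n\mathcal J=\mathbb B\nabla\psi_n+F_n$. The expression $\partial_xF_n$ contains no derivative of $\nabla\psi$ of order above $\max(n,1)$. Each of its terms is of one of three kinds: it contains a factor $\varepsilon$ and a factor of size $\mathcal N$; or it contains an $x$-derivative of $g-\bar g$; or it contains two factors of size $\mathcal N$. In each term, at most one derivative of $\nabla\psi$ has order above three. Hence
$$\|\partial_xF_n\|\lesssim\varepsilon\mathcal N,\qquad|\partial_x\mathbb B|\lesssim\varepsilon.$$
Since $F_n$ vanishes at the inlet and the interval has length $O(L)$, we also get $\|F_n(x)\|^2\lesssim\varepsilon\int_{t_-L}^x\mathcal N^2$.

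Multiply $\operatorname{div}\partial_x^n\mathcal J=0$ by $\partial_x\psi_n$ and integrate over $\Sigma$. The wall term vanishes, and the mixed second-order terms cancel by the symmetry of $\mathbb B$. We obtain
$$\frac d{dx}\int_\Sigma\Big(-\tfrac12\mathbb B^{00}(\partial_x\psi_n)^2+\tfrac12\sum_{i,l=1}^2\mathbb B^{il}\partial_i\psi_n\partial_l\psi_n+F_n'\cdot\nabla_y\psi_n\Big)\lesssim\varepsilon\mathcal N^2.$$
Therefore $\|\nabla\psi_n(x)\|^2\lesssim\varepsilon\int_{t_-L}^x\mathcal N^2$.

It remains to recover the $y$-derivatives. The derivatives of $\mathcal J-\bar{\mathbb B}\nabla\psi$ up to order five are $O(\delta+\mathcal N^2)$ in $L^2(\Sigma)$. For $l\ge1$ and $n+l\le5$, the elliptic Neumann estimate on $\Sigma$ gives
$$\|\nabla\psi_n\|_{H^l}\lesssim\delta+\mathcal N^2+\sum_{i\le n+1}\|\nabla\psi_i\|_{H^{l-1}}+\sum_{i<n}\|\nabla\psi_i\|_{H^l}.$$
Induct on $l$, and on $n$ for fixed $l$, and then absorb $\mathcal N^2$. This gives $\mathcal N^2\lesssim\delta^2+\varepsilon\int_{t_-L}^x\mathcal N^2$. Gronwall's inequality yields $\mathcal N\lesssim\delta$. ∎

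**Proof of Theorem A.** Rescale so that $r_1-r_s=1$, and put $x=|\mathbf x|-r_s$. Lambert's equal-area projection identifies $\Sigma_*$ with a planar domain $\Sigma$ on which the round metric $\sigma$ has determinant $1$. The Euclidean metric is
$$\bar g=dx^2+(r_s+x)^2\sigma.$$
This is case (I) with $A=(r_s+t)^2$, and the radial flows are the hydraulic flows.

Let $g$ be the pullback of the Euclidean metric by $\Psi$, and take $\zeta=0$. The pulled-back data satisfy (2.3) with $C\delta$ in place of $\delta$. Theorem 1 applies. ∎

If $\Psi$ is smooth, equals the identity near the inlet, and is $\delta$-close to the identity in $C^7$, then Proposition 8 supplies the incoming flow.

**Proof of Theorem B.** We choose coordinates by Moser's flow method [12]. Let $\Sigma=\Sigma_0$. The Neumann problem defining $\varphi$ is solvable, because $|\Sigma_t|A'/A=\frac d{dt}|\Sigma_t|$ is the integral of the normal velocity. Normalized to have mean zero, $\varphi$ is smooth in all variables and vanishes for $t$ near $t_-$.

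Define $\mathsf F$ by
$$\partial_t\mathsf F=\nabla_{x_\perp}\varphi(t,\mathsf F),\qquad\mathsf F(0,y)=y.$$
The boundary condition for $\varphi$ makes $\mathsf F(t,\cdot)$ a diffeomorphism of $\Sigma$ onto $\Sigma_t$. By Liouville's formula, its Jacobian is $A(t)$. Thus $h=|d_y\mathsf F|^2$ satisfies $\sqrt{\det h}=A(t)$.

Put $f(t,y)=\varphi(t,\mathsf F(t,y))$, so that $d_yf=\partial_t\mathsf F\cdot d_y\mathsf F$. Parametrize the nozzle by
$$x_1=x-\varepsilon f(\varepsilon x,y),\qquad x_\perp=\mathsf F(\varepsilon x_1,y).$$
For small $\varepsilon$ this is a diffeomorphism that maps the wall onto the wall. We have
$$dx_1=dx-\varepsilon\,d_yf+O(\varepsilon^2),\qquad dx_\perp=d_y\mathsf F+\varepsilon\,\partial_t\mathsf F\,dx+O(\varepsilon^2).$$
The terms of order $\varepsilon$ in $dx_1^2+|dx_\perp|^2$ cancel. Hence the Euclidean metric is
$$g=\bar g+\varepsilon^2g_2(\varepsilon x,y,\varepsilon),$$
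where $g_2$ is smooth and vanishes near the inlet. By the implicit function theorem, the exit plane $x_1=L$ is a graph $x=L+\zeta(y)$ with $|\zeta|_{C^3}\lesssim\varepsilon$.

Both hydraulic flows extend slightly beyond their intervals, since they are not sonic there. Proposition 8 applies with $\delta=C\varepsilon^2$ and gives the incoming flow. Then (2.3) holds with $\delta=C'\varepsilon^2$, which is at most $c_0\varepsilon$ for small $\varepsilon$.

Theorem 1, case (II), gives a solution with $|\xi|\lesssim\varepsilon$ and $|U-\bar U_+|\lesssim\varepsilon^2$. In Cartesian coordinates $\partial_x=(1,\varepsilon\nabla_{x_\perp}\varphi)+O(\varepsilon^2)$, and $x_1=x+O(\varepsilon)$. The stated expansions follow. ∎

## References

1. M. Bae, M. Feldman, Transonic shocks in multidimensional divergent nozzles, *Arch. Ration. Mech. Anal.* 201 (2011).
2. S. Chen, Transonic shocks in 3-D compressible flow passing a duct with a general section for Euler systems, *Trans. Amer. Math. Soc.* 360 (2008), 5265–5289.
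3. S. Chen, H. Yuan, Transonic shocks in compressible flow passing a duct for three-dimensional Euler systems, *Arch. Ration. Mech. Anal.* 187 (2008), 523–556.
4. P. Constantin, An Eulerian–Lagrangian approach for incompressible fluids: local theory, *J. Amer. Math. Soc.* 14 (2001).
5. R. Courant, K. O. Friedrichs, *Supersonic Flow and Shock Waves*, Interscience, 1948.
6. B. Fang, Z. Xin, On admissible locations of transonic shock fronts for steady Euler flows in an almost flat finite nozzle with prescribed receiver pressure, arXiv:1908.02463.
7. D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.
8. H. Koch, Mixed problems for fully nonlinear hyperbolic equations, *Math. Z.* 214 (1993).
9. J. Li, Z. Xin, H. Yin, Transonic shocks for the full compressible Euler system in a general two-dimensional de Laval nozzle, *Arch. Ration. Mech. Anal.* 207 (2013).
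10. G. M. Lieberman, *Oblique Derivative Problems for Elliptic Equations*, World Scientific, 2013.
11. L. Liu, G. Xu, H. Yuan, Stability of spherically symmetric subsonic flows and transonic shocks under multidimensional perturbations, *Adv. Math.* 291 (2016), 696–757.
12. J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965).
13. J. Serrin, Mathematical principles of classical fluid mechanics, *Handbuch der Physik* VIII/1, Springer, 1959.
14. S. Weng, Three dimensional spherical transonic shock in a hemispherical shell, arXiv:2503.14886.
15. S. Weng, C. Xie, Z. Xin, Structural stability of the transonic shock problem in a divergent three dimensional axisymmetric perturbed nozzle, arXiv:1908.01694.
16. S. Weng, Z. Xin, Existence and stability of cylindrical transonic shock solutions under three dimensional perturbations, arXiv:2304.02429.
17. S. Weng, W. Yang, Stability of steady transonic shocks with constant states in 3D rectangular nozzles under small external forces, arXiv:2610.07586.
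18. H. Yuan, Q. Zhao, Subsonic flows passing a duct for three-dimensional steady compressible Euler system with friction, arXiv:1711.11431.
19. H. Yuan, Q. Zhao, Stabilization effect of frictions for transonic shocks in steady compressible Euler flows passing three-dimensional ducts, arXiv:1803.11071.
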